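\documentclass[english]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{babel}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{HJ}{Theorem (Hales--Jewett \cite{HJ})}
\newtheorem*{Otto}{Theorem (Otto \cite{Otto})}
\newtheorem*{RZ}{Theorem (Ribes--Zalesskii \cite{RZ})}


\begin{document}

\title{A Ramsey Theorem for Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A basic question in structural Ramsey theory asks whether the class of all finite groups has a precompact Ramsey expansion. We show that it does: finite groups, each equipped with an arbitrary linear order in which the identity comes first, form a Ramsey class. In particular every finite group has finite Ramsey degree, and the automorphism group of Hall's universal group has a metrizable universal minimal flow.
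\end{abstract}

\section{Introduction}

We begin with some terminology. An \emph{embedding} of groups is an injective homomorphism, and $G^{*}$ denotes $G\setminus\{1\}$. The \emph{Ramsey degree} of a finite group $A$ is the least $t$, if there is one, with the following property: for every finite group $B$ and every $r$ there is a finite group $C$ such that, however the subgroups of $C$ isomorphic to $A$ are $r$-coloured, some subgroup isomorphic to $B$ contains at most $t$ colours. A \emph{listed group} is a finite group together with a linear order on its elements in which the identity is least. The order need not respect the multiplication in any way. A \emph{listed embedding} is an embedding that preserves the order.

Ramsey theorems are known within some classes of abelian groups. Graham, Leeb and Rothschild \cite{GLR} proved one for elementary abelian $p$-groups, and Voigt \cite{Voigt} studied general finite abelian groups. Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{HN} proved a Ramsey theorem for ordered structures with partial operations. This applies to listed groups, but the structure it produces is only a partial multiplication table, and there is no reason for it to lie inside a group.

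The question for the class of all finite groups is whether it has a precompact Ramsey expansion, or equivalently whether all Ramsey degrees are finite; see the survey of Hubi\v{c}ka and Kone\v{c}n\'y \cite{HK}. Ma\v{s}ulovi\'c and Tolji\'c \cite{MT} recently showed that the infinite analogue fails: Hall's universal group, the Fra\"iss\'e limit of the finite groups, does not have finite big Ramsey degrees. Our aim is to show that the finite question has a positive answer.

\begin{theorem}\label{main}
For all listed groups $A$ and $B$ and every $r$ there is a listed group $C$ with the following property. Whenever the listed embeddings $A\to C$ are $r$-coloured, there is a listed embedding $f\colon B\to C$ such that the maps $fe$, for $e\colon A\to B$ a listed embedding, all have the same colour.
\end{theorem}

A group $A$ has $(|A|-1)!/|\mathrm{Aut}(A)|$ listings up to isomorphism. Applying Theorem~\ref{main} to each of them in turn gives the first assertion below. The second follows from the first by the Kechris--Pestov--Todor\v{c}evi\'c correspondence \cite{KPT}, in the form due to Zucker \cite{Zucker}: the automorphism group of a Fra\"iss\'e limit has a metrizable universal minimal flow if and only if all its finite substructures have finite Ramsey degree.

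\begin{corollary}
Every finite group $A$ has Ramsey degree at most $(|A|-1)!/|\mathrm{Aut}(A)|$. The universal minimal flow of the automorphism group of Hall's universal group is metrizable.
\end{corollary}

We do not determine the exact Ramsey degrees.

\section{The proof of Theorem 1}

Our plan resembles one in the work of Leader and R\"aty \cite{LR} on intervals in the Hales--Jewett theorem. They give each word a pattern, and deal with the patterns one at a time to reach a subspace on which colour depends only on pattern. What remains is a small problem about the patterns themselves. A similar scheme appears here three times, with three different notions of pattern. In our setting the step that deals with one pattern is an amalgamation, as in the partite construction of Ne\v{s}et\v{r}il and R\"odl \cite{NR2}.

The difficulty is to stay inside a group. In the Hales--Jewett cube over a set of embeddings $A\to F$, a combinatorial line usually does not give a copy of $F$. However, it does give one after projection to an active coordinate. Using this, we build a Ramsey configuration of copies of $F$ in which \emph{each single copy} can be realised in some group. A random choice then produces a configuration in which \emph{all} the copies can be realised at once. This proves the theorem with an infinite group in place of $C$, and in the last stage we make the group finite.

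Throughout, $r$ and a non-trivial finite group $A$ are fixed. Other groups may be infinite unless we say otherwise. We do not distinguish between an embedding of $A$ and its restriction to $A^{*}$.

Besides Ramsey's theorem and standard combinatorial group theory \cite{LS,Serre}, we need three results. A \emph{variable word} over $\Sigma$ is a word $w\in(\Sigma\cup\{*\})^{n}$ containing at least one $*$. The coordinates holding $*$ are \emph{active}, and $w(s)$ is obtained by replacing each $*$ by $s$.

\begin{HJ}
For every finite set $\Sigma$ there is an $n$ such that, for every $r$-colouring of $\Sigma^{n}$, there is a variable word $w$ with $\{w(s):s\in\Sigma\}$ monochromatic.
\end{HJ}

\begin{Otto}
For every finite set $E$ and every $N$ there is a finite group $G$, generated by $E$ as a set of distinct involutions, with the following property. Write $G_{\alpha}$ for the subgroup generated by $\alpha\subset E$. If $2\le k\le N$, and $\alpha_i\subset E$ and $g_i\in G$ satisfy $g_{i+1}\in g_iG_{\alpha_i}$ for all $i\in\mathbb{Z}_k$, then for some $i$ the cosets $g_iG_{\alpha_{i-1}\cap\alpha_i}$ and $g_{i+1}G_{\alpha_i\cap\alpha_{i+1}}$ meet.
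\end{Otto}

The case $k=2$ says that $G_{\alpha}\cap G_{\beta}=G_{\alpha\cap\beta}$.

\begin{RZ}
If $K_1,\dots,K_m$ are finitely generated subgroups of a free group, then the set $K_1K_2\cdots K_m$ is closed in the profinite topology.
\end{RZ}

\subsection*{Gluing groups}

The first lemma is in the spirit of the developability theorem of Januszkiewicz and \'Swi\k{a}tkowski \cite{JS} for $6$-large complexes of groups. We give a direct proof.

\begin{lemma}\label{glue}
Let $D$ be the union of a family of groups, called blocks, any two of which intersect in a common subgroup. Suppose that
\begin{quote}
$(*)$ if $3\le k\le5$ and $x_i\in D$ $(i\in\mathbb{Z}_k)$ are such that each pair $x_i,x_{i+1}$ lies in a block, then some triple $x_{i-1},x_i,x_{i+1}$ lies in a block.
\end{quote}
Let $\Gamma$ be the group generated by $D$ subject to the multiplication tables of the blocks. Then the natural map $D\to\Gamma$ is injective.
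\end{lemma}

\begin{proof}
Consider finite connected plane graphs, with loops and multiple edges allowed, whose directed edges are labelled by elements of $D$ so that reversing an edge inverts its label. A closed walk is \emph{trivial} if its labels lie in one block and have product $1$. Call such a graph a \emph{diagram} if every bounded face is bounded by a trivial walk of length at most $3$. Call a diagram \emph{bad} if its outer boundary is a non-trivial walk of length $b\le2$. If two distinct elements of $D$ are equal in $\Gamma$, then van Kampen's lemma gives a bad diagram. Choose one with as few vertices as possible, and subject to this with as few edges as possible.

Any cycle of length at most $2$ other than the outer boundary encloses a smaller diagram, and so is trivial. The outer boundary therefore does not consist of two loops. Nor is it one edge traversed twice, so it is a cycle. If there were another cycle of length at most $2$, we could delete its interior and one of its edges, and obtain a smaller bad diagram. So there is none, and it follows that every bounded face has length exactly $3$.

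If there are $m$ vertices, then by Euler's formula the degrees sum to $6m-6-2b$. This is less than $6(m-b)+2b$, so some vertex $v$ not on the outer boundary has degree $k\le5$. There is no loop at $v$. Let $x_1,\dots,x_k$ be the labels of the edges leaving $v$, in cyclic order. Consecutive labels lie in a common block, and deleting $v$ leaves a face with boundary labels $x_1^{-1}x_2,\dots,x_k^{-1}x_1$.

If $k\ge4$, take a triple $x_{i-1},x_i,x_{i+1}$ as in $(*)$ and draw a diagonal labelled $x_{i-1}^{-1}x_{i+1}$. This cuts off a trivial triangle and leaves a face of the same form with $x_i$ omitted. Once $k\le3$ all the $x_i$ lie in one block, by $(*)$ if $k=3$, so the remaining face is trivial. We have found a bad diagram with fewer vertices, which is a contradiction.
\end{proof}

\subsection*{From one copy to all copies}

A \emph{frame} is a pair $(V,\Sigma)$, where $V$ is a finite set and $\Sigma$ is a non-empty set of injections $A^{*}\to V$ such that $s(a)=s'(a')$ implies $a=a'$. We call the members of $\Sigma$ \emph{points}. For $v,v'\in V$ write $v\approx v'$ if either $v=v'$, or $v=s(a)$ and $v'=s'(a)$ for some $s,s'\in\Sigma$ and $a\in A^{*}$. This is an equivalence relation. A group $F$ \emph{realises} the frame if $V$ is identified with a subset of $F^{*}$ in such a way that every point is an embedding $A\to F$.

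A \emph{Ramsey system} for $(V,\Sigma)$ is a finite set $W$ with a set $\mathcal{I}$ of injections $V\to W$, called \emph{copies}, such that
\begin{itemize}
\item[(a)] if $\iota,\iota'\in\mathcal{I}$ and $\iota(v)=\iota'(v')$, then $v\approx v'$;
\item[(b)] for every $r$-colouring of $\mathcal{I}\Sigma=\{\iota s:\iota\in\mathcal{I},\,s\in\Sigma\}$ there is a copy $\iota$ with $\iota\Sigma$ monochromatic.
\end{itemize}
By (a), the pair $(W,\mathcal{I}\Sigma)$ is again a frame. Given a group $F$ realising $(V,\Sigma)$, we say that a group $H$ \emph{carries} the copy $\iota$ if $H$ realises $(W,\mathcal{I}\Sigma)$ and $\iota$ extends to an embedding $F\to H$. We denote this embedding by $\iota$ as well.

The next proof makes a random choice inside each edge of a sparse hypergraph, an idea that we take from \cite{NR1}. It is important that the new system does not depend on $F$.

\begin{lemma}\label{random}
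Given a Ramsey system $(W,\mathcal{I})$ for a frame $(V,\Sigma)$, there is a Ramsey system $(X,\mathcal{J})$ for the same frame such that the following holds for every group $F$ realising $(V,\Sigma)$.
\begin{itemize}
\item[(i)] If each $\iota\in\mathcal{I}$ is carried by some group $H_{\iota}$, then a single group $\Gamma$ carries every $\kappa\in\mathcal{J}$.
\item[(ii)] Suppose in addition that $\theta\colon F\to\Delta$, $\sigma\colon A\to\Delta$ and $\theta_{\iota}\colon H_{\iota}\to\Delta$ are homomorphisms with $\theta_{\iota}\iota=\theta$ and $\theta_{\iota}p=\sigma$ for all $\iota\in\mathcal{I}$ and $p\in\mathcal{I}\Sigma$. Then there is a homomorphism $\theta'\colon\Gamma\to\Delta$ with $\theta'\kappa=\theta$ for all $\kappa\in\mathcal{J}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\Pi=\mathcal{I}\Sigma$ and choose an integer $d>|\Pi||\mathcal{I}|\log r$. Let $G$ be given by Otto's theorem for $E=\Pi\times[d]$ and $N=5$. For $v\in W$ let $\alpha(v)$ be the set of $(p,i)\in E$ with $v\in p(A^{*})$. Define
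\[
X=\{(v,gG_{\alpha(v)}):v\in W,\ g\in G\},
\]
and for $g\in G$ define an injection $\beta_g\colon W\to X$ by $\beta_g(v)=(v,gG_{\alpha(v)})$.

For $p\in\Pi$ the map $\beta_gp$ depends only on $p$ and the coset $gG_{\{p\}\times[d]}$, so there are at most $|\Pi||G|/d$ such maps. Choose copies $\iota_g\in\mathcal{I}$, for $g\in G$, uniformly and independently at random. Fix an $r$-colouring of the maps $\beta_gp$. By (b), for each $g$ the set $\beta_g\iota_g\Sigma$ is monochromatic with probability at least $1/|\mathcal{I}|$. So the probability that some colouring leaves none of these sets monochromatic is at most
\[
r^{|\Pi||G|/d}\,e^{-|G|/|\mathcal{I}|}<1 .
\]
We may therefore fix the $\iota_g$ so that $\mathcal{J}=\{\beta_g\iota_g:g\in G\}$ satisfies (b). It also satisfies (a), because $\beta_g(v)=\beta_h(v')$ implies $v=v'$.

Now let $F$ and the groups $H_{\iota}$ be given. For each $g\in G$ take a copy $H_g$ of $H_{\iota_g}$, and identify its subset $W$ with $\beta_g(W)$. Identify all the identity elements, and otherwise keep the $H_g$ disjoint. We check that these groups satisfy the conditions of Lemma~\ref{glue}.

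Let $g\ne h$. Since $G_{\alpha}\cap G_{\beta}=G_{\alpha\cap\beta}$, there is a least set $\gamma\subset E$ with $g^{-1}h\in G_{\gamma}$, and it is non-empty. We have $\beta_g(v)=\beta_h(v)$ exactly when $\gamma\subset\alpha(v)$, that is, when $v\in p(A^{*})$ for every point $p$ occurring in $\gamma$. Hence $H_g\cap H_h$ corresponds to the intersection of the subgroups $p(A)$ over these points. This is a subgroup of both $H_g$ and $H_h$, and in both its multiplication is the one inherited from $A$ through any such $p$.

Next let $x_1,\dots,x_k$ be as in $(*)$. If some $x_i$ is the identity, or lies in only one block, then the conclusion is immediate. So we may assume that $x_i=(v_i,K_i)\in X$ for all $i$, where $K_i$ is a coset of $G_{\alpha_i}$ and $\alpha_i=\alpha(v_i)$. The blocks containing $x_i$ are the $H_g$ with $g\in K_i$. Pick $g_i\in K_{i-1}\cap K_i$, so that $g_{i+1}\in g_iG_{\alpha_i}$. For some $i$ the cosets $g_iG_{\alpha_{i-1}\cap\alpha_i}$ and $g_{i+1}G_{\alpha_i\cap\alpha_{i+1}}$ have a common element $g$. Then $g\in K_{i-1}\cap K_i\cap K_{i+1}$, which proves $(*)$.

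The group $\Gamma$ of Lemma~\ref{glue} now proves (i). For (ii), note that $H_g\cap H_h$ lies in the image of a point $\beta_gp=\beta_hp$, on which both $\theta_{\iota_g}$ and $\theta_{\iota_h}$ are given by $\sigma$. So these homomorphisms combine to give $\theta'$.
\end{proof}

\subsection*{Ramsey systems in groups}

We first treat the case in which some homomorphism identifies all the points. Again the system must not depend on the group.

\begin{lemma}\label{retract}
Every frame $(V,\Sigma)$ has a Ramsey system with the following property. Let $F$ realise the frame, and let $\theta\colon F\to\Delta$ be a homomorphism such that $\theta s$ is the same embedding $\sigma\colon A\to\Delta$ for all $s\in\Sigma$. Then there are a group $\Gamma$ carrying every copy $\kappa$, and a homomorphism $\theta'\colon\Gamma\to\Delta$ with $\theta'\kappa=\theta$ for every $\kappa$.
\end{lemma}

\begin{proof}
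Let $n$ be given by the Hales--Jewett theorem for $\Sigma$, and let $U$ be the union of the images of the points. Let $W$ consist of the tuples $(s_1(a),\dots,s_n(a))$ with $s_j\in\Sigma$ and $a\in A^{*}$, together with a new element $(w,v)$ for each variable word $w$ and each $v\in V\setminus U$.

For a variable word $w$ define $\iota_w\colon V\to W$ as follows. If $v\notin U$ then $\iota_w(v)=(w,v)$. If $v=s(a)$ then $\iota_w(v)$ has $j$th coordinate $v$ when $j$ is active, and $w_j(a)$ otherwise. These maps satisfy (a). They satisfy (b) because $\iota_ws$ is the point $a\mapsto(s_1(a),\dots,s_n(a))$, where $(s_1,\dots,s_n)=w(s)$. We shall show that Lemma~\ref{random}, applied to this system, gives what we want.

Let $F$ and $\theta$ be given. Let $F_0\le F$ be generated by $U$, and let $\rho=\sigma^{-1}\theta\colon F_0\to A$, so that $\rho(s(a))=a$. Fix $w$. The map $\iota_w|_U$ extends to an embedding $F_0\to F_0^{\,n}$, whose $j$th coordinate sends $x$ to $x$ when $j$ is active and to $w_j(\rho x)$ otherwise. Form the amalgamated free product of $F$ and $F_0^{\,n}$ along this embedding.

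The tuples in $W$ lie in $F_0^{\,n}$, and we identify $(w,v)$ with $v\in F$. These elements are all distinct. Indeed, if $v\in V\setminus U$ then either $v\notin F_0$, in which case $v$ lies outside $F_0^{\,n}$, or $v$ becomes a tuple with a coordinate outside $U$. Adjoining the remaining elements of $W$ as free generators, we obtain a group $H_w$ that carries $\iota_w$.

Define $\theta_w\colon H_w\to\Delta$ to be $\theta$ on $F$, the map $y\mapsto\theta(y_1)$ on $F_0^{\,n}$, and trivial on the free generators. The first two agree on $F_0$, since $\theta s\rho=\theta$ there for each $s\in\Sigma$. Also $\theta_wp=\sigma$ for every point $p$. So both parts of Lemma~\ref{random} apply.
\end{proof}

We now remove the hypothesis on $\theta$. Here the pattern of a point will be a word in the Hales--Jewett cube.

\begin{lemma}\label{general}
If $F$ realises a frame $(V,\Sigma)$, then the frame has a Ramsey system all of whose copies are carried by a single group.
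\end{lemma}

\begin{proof}
Let $n$ be given by the Hales--Jewett theorem for $\Sigma$. A \emph{picture} is a finite set $Y$ with a finite family of injections $L\colon V\to Y$ satisfying (a), each $L$ being tagged with a variable word $w_L$ of length $n$. We say that the point $Ls$ has \emph{pattern} $w_L(s)\in\Sigma^{n}$. (It does no harm if a point has several patterns.) A picture is \emph{sound} if for each $j\in[n]$ there are a group $F_j$ and a homomorphism $\theta_j\colon F_j\to F$ such that
\begin{itemize}
\item $F_j$ realises the frame consisting of $Y$ and all the points $Ls$;
\item $\theta_jLs$ is the $j$th letter of $w_L(s)$, for all $L$ and $s$;
\item if $j$ is active in $w_L$, then $L$ extends to an embedding $F\to F_j$.
\end{itemize}

Let $Y_0$ consist of disjoint copies of $V$, one tagged with each variable word $w$. To see that $Y_0$ is sound, let $F_j$ be a free product with one factor for each $w$. If $j$ is active in $w$, the factor is $F$ and $\theta_j$ is the identity on it. Otherwise the factor is $F\times A$, with $\theta_j(x,a)=w_j(a)$. In this case we place $v\in V$ at $(v,a)$ if $v=s(a)$ for some $s\in\Sigma$, and at $(v,1)$ if not.

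Enumerate $\Sigma^{n}$ as $u^{1},\dots,u^{k}$. Given a sound picture $Y_{t-1}$, let $\Sigma_t$ be the set of its points of pattern $u^{t}$. Let $(Y_t,\mathcal{I})$ be the system given by Lemma~\ref{retract} for the frame $(Y_{t-1},\Sigma_t)$. We make $Y_t$ into a picture using the maps $\iota L$, for $\iota\in\mathcal{I}$, where $\iota L$ has the tag $w_L$.

Condition (a) holds. Indeed, if $\iota L(v)=\iota'L'(v')$ then either $L(v)=L'(v')$, or $L(v)=Ms(a)$ and $L'(v')=M's'(a)$ for some points $Ms$ and $M's'$ of $Y_{t-1}$. In both cases (a) for $Y_{t-1}$ gives $v\approx v'$. Moreover, for each $j$ we have $\theta_jq=u^{t}_j$ for all $q\in\Sigma_t$. So Lemma~\ref{retract} applies to $F_j$ and $\theta_j$, and the group and homomorphism that it provides show that $Y_t$ is sound.

Suppose that the points of $Y_k$ are $r$-coloured. There is a copy of $Y_{k-1}$ in which all the points of pattern $u^{k}$ have the same colour. Inside it there is a copy of $Y_{k-2}$ in which the same is true for $u^{k-1}$, and so on. We end with a copy of $Y_0$ in which colour depends only on pattern. This defines a colouring of $\Sigma^{n}$. If $w$ gives a monochromatic line for it, then the copy of $V$ tagged with $w$ has all its points of one colour.

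Thus $Y_k$ is a Ramsey system for $(V,\Sigma)$. Each of its copies $L$ is carried by $F_j$, where $j$ is any active coordinate of $w_L$. Lemma~\ref{random}(i) completes the proof.
\end{proof}

From now on $A$ and $B$ are listed, and $\mathcal{E}$ is the set of listed embeddings $A\to B$. We may assume that $\mathcal{E}$ is non-empty. A \emph{labelled family} consists of a group $\Gamma$, a finite set $V\subset\Gamma^{*}$, a map $\lambda\colon V\to\mathbb{N}$ and a set $\mathcal{B}$ of embeddings $f\colon B\to\Gamma$, such that $f(B^{*})\subset V$ and $\lambda f$ is strictly increasing on $B^{*}$ for every $f\in\mathcal{B}$. In the next proof the pattern of an embedding is its set of labels.

\begin{lemma}\label{infinite}
There is a labelled family such that, for every $r$-colouring of $\{fe:f\in\mathcal{B},\,e\in\mathcal{E}\}$, there is an $f\in\mathcal{B}$ with $f\mathcal{E}$ monochromatic.
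\end{lemma}

\begin{proof}
By Ramsey's theorem, choose $N$ such that every $r$-colouring of the $|A^{*}|$-subsets of $[N]$ has a monochromatic set of size $|B^{*}|$. Start with the free product of copies $B_R$ of $B$, one for each $R\subset[N]$ of size $|B^{*}|$, and label $B_R^{*}$ by $R$ in increasing order. In any labelled family, call $\lambda fe(A^{*})$ the \emph{pattern} of $fe$.

Take in turn each set $S$ that occurs as a pattern in this first family. In the current family, let $\Sigma$ be the set of maps $fe$ of pattern $S$. For $s\in\Sigma$ the map $\lambda s$ is the increasing bijection $A^{*}\to S$. So $(V,\Sigma)$ is a frame, realised by the current group, and $v\approx v'$ implies $\lambda(v)=\lambda(v')$. Apply Lemma~\ref{general}. By (a) we may label the union of the sets $\iota(V)$ by $\lambda(\iota v)=\lambda(v)$. The maps $\iota f$ then form the next labelled family.

Given a colouring in the last family, we go back through the steps as before. We reach a copy of the first family in which the colour of $fe$ depends only on its pattern. Colour the $|A^{*}|$-subsets of $[N]$ accordingly, giving arbitrary colours to those that are not patterns. If $R$ is monochromatic, then the copy of $B_R$ is as required.
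\end{proof}

\subsection*{Making the group finite}

Fix $\Gamma$, $V$, $\lambda$ and $\mathcal{B}$ as in Lemma~\ref{infinite}, and let $p_1,\dots,p_k$ be the distinct maps $fe$. These will be our last set of patterns. We do not know that $\Gamma$ is residually finite. Instead we build finite groups that map to $\Gamma$ `locally'. The use of the Ribes--Zalesskii theorem to obtain finite structures goes back to Herwig and Lascar \cite{HL}.

Let $\mathcal{T}$ be the set of all the subgroups $f(B)$ and $p_t(A)$ of $\Gamma$. For $\ell\ge2$, an \emph{$\ell$-model} is a group $P$ with finitely generated subgroups $P_T$ and homomorphisms $\pi_T\colon P_T\to T$, for $T\in\mathcal{T}$, such that
\[
g_1\cdots g_m=1\quad\Longrightarrow\quad\pi_{T_1}(g_1)\cdots\pi_{T_m}(g_m)=1
\]
whenever $m\le\ell$ and $g_i\in P_{T_i}$. Taking $m=2$ shows that the maps $\pi_T$ agree on overlaps, so we denote them all by $\pi$. A \emph{morphism} of models is a homomorphism $P\to P'$ that maps each $P_T$ into $P'_T$ and commutes with $\pi$.

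Let $h$ be a member of $\mathcal{B}$ or one of the $p_t$. A \emph{lift} of $h$ is a homomorphism $h'$ to $P$, with the same domain as $h$, such that $h'(x)\in P_T$ and $\pi h'(x)=h(x)$ whenever $h(x)\in T\in\mathcal{T}$. Lifts are embeddings, morphisms take lifts to lifts, and if $f'$ lifts $f$ then $f'e$ lifts $fe$.

\begin{lemma}\label{quotient}
Every finitely generated virtually free $\ell$-model $P$ has a morphism to a finite $\ell$-model.
\end{lemma}

\begin{proof}
Let $Z$ be the union of the finitely many sets $\pi_{T_1}^{-1}(\gamma_1)\cdots\pi_{T_m}^{-1}(\gamma_m)$ with $m\le\ell$, $\gamma_i\in T_i$ and $\gamma_1\cdots\gamma_m\ne1$. Then $1\notin Z$.

Let $\Phi$ be a free normal subgroup of finite index in $P$. Each fibre of $\pi_T$ is a finite union of cosets of $\Phi\cap\ker\pi_T$, which is finitely generated since it has finite index in $P_T$. Hence $Z$ is a finite union of translates of products of finitely generated subgroups of $\Phi$. By the Ribes--Zalesskii theorem $Z$ is closed in the profinite topology of $P$, so some normal subgroup $K$ of finite index misses $Z$. The case $m=1$ shows that $\pi_T$ factors through the image of $P_T$ in $P/K$, and the general case shows that $P/K$ is then an $\ell$-model.
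\end{proof}

\begin{lemma}\label{step}
Let $\ell\ge2$, let $P$ be a finite $2\ell$-model, and let $p$ be one of the $p_t$. Suppose that the set $\Sigma$ of lifts of $p$ to $P$ is non-empty. Then there is a finite $\ell$-model $P'$ such that, for every $r$-colouring of the lifts of $p$ to $P'$, there is a morphism $\iota\colon P\to P'$ with $\iota\Sigma$ monochromatic.
\end{lemma}

\begin{proof}
Let $n$ be given by the Hales--Jewett theorem for $\Sigma$, and put $S=p(A)$. Define
\[
Q=\{y\in P_S^{\,n}:\pi y_1=\dots=\pi y_n\},\qquad Q_T=Q\cap P_T^{\,n}.
\]
The map $y\mapsto\pi y_1$ is a homomorphism on $Q$, which we also call $\pi$. For a variable word $w$, define an embedding $\iota_w\colon P_S\to Q$ whose $j$th coordinate sends $x$ to $x$ when $j$ is active and to $w_j(p^{-1}\pi x)$ otherwise. Then $\pi\iota_w=\pi$. Also, for $x\in P_S$,
\begin{equation}\label{types}
x\in P_T\quad\Longleftrightarrow\quad\iota_w(x)\in Q_T .
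\end{equation}
The forward direction holds because $\pi x\in T$ and each letter of $w$ is a lift. The backward direction is seen in an active coordinate.

Let $G$ be the tree product obtained from $Q$ by attaching, for each $w$, a copy $P^{w}$ of $P$, amalgamated along $\iota_w\colon P_S\to Q$. As a finite tree product of finite groups, $G$ is virtually free. A \emph{letter of type $T$} is an element of $Q_T$ or of some $P^{w}_T$. The \emph{value} of a word in letters is the product in $\Gamma$ of their images under $\pi$. We claim that if a word of the form
\begin{equation}\label{form}
u_1z_1u_2z_2\cdots z_{\ell-1}u_{\ell}
\end{equation}
equals $1$ in $G$, then it has value $1$. Here each $u_i$ is a word in letters of a single type $T_i$, each $z_i$ is a word in letters of type $S$, and any of these words may be empty.

We use induction on the number of maximal runs of letters taken from a single $P^{w}$. If there are none then the word lies in $Q$, where $\pi$ is a homomorphism. Otherwise, by the normal form theorem for tree products, one of two things happens.
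\begin{itemize}
\item Some maximal run $R$ from $P^{w}$ has product $x\in P^{w}_S$. We replace $R$ by the letter $\iota_w(x)\in Q$. Since $R$ splits into at most $2\ell-1$ pieces, each of a single type, and $P$ is a $2\ell$-model, the value of $R$ is $\pi x$.
\item Some run $R$ of letters from $Q$, lying between two runs from the same $P^{w}$, has product $\iota_w(x)$ with $x\in P_S$. We replace $R$ by the letter $x\in P^{w}$. Again the value of $R$ is $\pi x$.
\end{itemize}
In both cases the product in $G$ and the value are unchanged, and the number of runs goes down. If $R$ lies within one $u_i$, then by (\ref{types}) the new letter has type $T_i$. If not, we give the new letter type $S$ and count it as part of some $z_i$. Either way the new word has the form (\ref{form}), and the claim follows.

Let $G_T$ be generated by the letters of type $T$. By the claim, the value defines homomorphisms $G_T\to T$ that make $G$ an $\ell$-model, and each map $P\to P^{w}\le G$ is a morphism. Let $P'$ be given by Lemma~\ref{quotient}. The morphism indexed by $w$ takes $s\in\Sigma$ to the image in $P'$ of the map $a\mapsto(s_1(a),\dots,s_n(a))$, where $(s_1,\dots,s_n)=w(s)$. So a colouring of the lifts of $p$ to $P'$ induces a colouring of $\Sigma^{n}$, and a monochromatic line gives the required morphism.
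\end{proof}

We can now finish the proof of Theorem~\ref{main}. Take the free product of copies $B_f$ of $B$, one for each $f\in\mathcal{B}$, and map it to $\Gamma$ by using $f$ on $B_f$. For $T\in\mathcal{T}$ take the subgroup generated by all the groups $f^{-1}(T)\le B_f$. This gives an $\ell$-model for every $\ell$, in which each $f$ has a lift. By Lemma~\ref{quotient} there is a finite $2^{k+1}$-model $C_0$ in which each $f$ has a lift. Applying Lemma~\ref{step} to $p_1,\dots,p_k$ in turn, we obtain finite models $C_1,\dots,C_k$, where $C_t$ is a $2^{k+1-t}$-model.

Let $C=C_k$. List its elements with the identity first, in such a way that $\lambda\pi$ is non-decreasing on the set where it is defined. Then all lifts to $C$ are listed embeddings.

Suppose that the listed embeddings $A\to C$ are $r$-coloured. Going back through the $k$ steps, we find a morphism $\iota\colon C_0\to C$ such that, for each $t$, the maps $\iota s$ with $s$ a lift of $p_t$ all have the same colour. Give this colour to $p_t$. By Lemma~\ref{infinite} there is an $f\in\mathcal{B}$ with $f\mathcal{E}$ monochromatic. If $f'$ is a lift of $f$ to $C_0$, then $\iota f'\colon B\to C$ is a listed embedding, and the maps $\iota f'e$ for $e\in\mathcal{E}$ all have the same colour. \qed

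\begin{thebibliography}{99}

\bibitem{GLR} R. L. Graham, K. Leeb and B. L. Rothschild, Ramsey's theorem for a class of categories, \emph{Adv. Math.} 8 (1972), 417--433.

\bibitem{HJ} A. W. Hales and R. I. Jewett, Regularity and positional games, \emph{Trans. Amer. Math. Soc.} 106 (1963), 222--229.

\bibitem{HL} B. Herwig and D. Lascar, Extending partial automorphisms and the profinite topology on free groups, \emph{Trans. Amer. Math. Soc.} 352 (2000), 1985--2021.

\bibitem{HK} J. Hubi\v{c}ka and M. Kone\v{c}n\'y, Twenty years of Ne\v{s}et\v{r}il's classification programme of Ramsey classes, arXiv:2501.17293.

\bibitem{HN} J. Hubi\v{c}ka and J. Ne\v{s}et\v{r}il, All those Ramsey classes (Ramsey classes with closures and forbidden homomorphisms), \emph{Adv. Math.} 356 (2019), 106791.

\bibitem{JS} T. Januszkiewicz and J. \'Swi\k{a}tkowski, Simplicial nonpositive curvature, \emph{Publ. Math. IH\'ES} 104 (2006), 1--85.

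\bibitem{KPT} A. S. Kechris, V. G. Pestov and S. Todor\v{c}evi\'c, Fra\"iss\'e limits, Ramsey theory, and topological dynamics of automorphism groups, \emph{Geom. Funct. Anal.} 15 (2005), 106--189.

\bibitem{LR} I. Leader and E. R\"aty, A note on intervals in the Hales--Jewett theorem, \emph{Electron. J. Combin.} 25(3) (2018).

\bibitem{LS} R. C. Lyndon and P. E. Schupp, \emph{Combinatorial Group Theory}, Springer, 1977.

\bibitem{MT} D. Ma\v{s}ulovi\'c and V. Tolji\'c, Hall's universal group does not have finite big Ramsey degrees, arXiv:2607.23618.

\bibitem{NR1} J. Ne\v{s}et\v{r}il and V. R\"odl, On a probabilistic graph-theoretical method, \emph{Proc. Amer. Math. Soc.} 72 (1978), 417--421.

\bibitem{NR2} J. Ne\v{s}et\v{r}il and V. R\"odl, The partite construction and Ramsey set systems, \emph{Discrete Math.} 75 (1989), 327--334.

\bibitem{Otto} M. Otto, Highly acyclic groups, hypergraph covers, and the guarded fragment, \emph{J. ACM} 59 (2012), Article 5.

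\bibitem{RZ} L. Ribes and P. A. Zalesskii, On the profinite topology on a free group, \emph{Bull. London Math. Soc.} 25 (1993), 37--43.

\bibitem{Serre} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Voigt} B. Voigt, The partition problem for finite abelian groups, \emph{J. Combin. Theory Ser. A} 28 (1980), 257--271.

\bibitem{Zucker} A. Zucker, Topological dynamics of automorphism groups, ultrafilter combinatorics, and the generic point problem, \emph{Trans. Amer. Math. Soc.} 368 (2016), 6715--6740.

\end{thebibliography}

\end{document}
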